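\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\sk}{\operatorname{sk}}

\begin{document}

\title{Cutting in the Same Places\\
{\large Asymptotically Optimal Two-Edit Correction in Almost-Linear Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct binary codes that correct any two insertions, deletions, or substitutions with redundancy $(2+o(1))\log_2 n$. This matches the sphere-packing lower bound in its leading term. Construction, encoding, and decoding are deterministic and take time $n^{1+o(1)}$. Even for two deletions, the smallest published coefficients were $4$ with efficient algorithms and $3$ without them. For every fixed $t$ and $\epsilon>0$, we also correct $t$ edits with redundancy $(2t-1+\epsilon)\log_2 n$, and list decode them with constant list size and redundancy $(t+\epsilon)\log_2 n$, both in time $O(n^{1+\epsilon})$. All three results rest on an efficient reduction, costing $o(\log n)$ bits, from edits to errors that preserve positions.
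\end{abstract}

\section{Introduction}

A deletion damages one bit and moves every bit after it. The damage alone would be easy to repair, since algebraic codes handle a few wrong symbols very economically. The movement is what defeats those codes, whose checks refer to positions that the receiver can no longer identify. A basic question is whether this loss of positions must be paid for in redundancy or in running time.

For one error it need not. Levenshtein showed that the Varshamov--Tenengolts checksum corrects a deletion with $\log n+O(1)$ redundant bits~\cite{VT65,Lev66}. For $t$ deletions he placed the optimal redundancy between $t\log n-O(1)$ and $2t\log n+O(1)$. Here and below, $t$ is fixed and logarithms have base two.

Efficient constructions approached the upper end of this range slowly. Brakensiek, Guruswami, and Zbarsky obtained the coefficient $O(t^2\log t)$ with near-linear decoding time~\cite{BGZ18}. Cheng, Jin, Li, and Wu obtained $O(t)$ in polynomial time~\cite{CJLW22}. The coefficients $8t$, $4t$, and $4t-1$ followed, with running times whose exponents grow with $t$~\cite{SB21,SGB20,SPCH22}. For two deletions, Guruswami and H{\aa}stad reached the coefficient $4$, and $3$ when the decoder may return two candidates~\cite{GH21}.

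Three recent papers reach the Gilbert--Varshamov coefficient $2t$ for arbitrary edits. Bui, Wang, Hagiwara, and Vu~\cite{BWHV26} and Xie and Chen~\cite{XC26} have an additive term $O(\log\log n)$, and Gabrys, Singhvi, and Yaakobi~\cite{GSY26} have an additive constant. Each of these encoders examines on the order of $n^{2t}$ error patterns or more. En Gad proved that codes with coefficient $2t-1$ exist for $t\ge2$, without efficient algorithms~\cite{EG26}. Gabrys, Singhvi, and Yaakobi ask for faster algorithms and for constructions matching this existence bound. Xie and Chen ask whether explicit codes can attain the coefficient $t$. We consider the following form of these questions.

\begin{problem}
Can efficient binary codes correct two edits with the optimal redundancy $(2+o(1))\log n$? For general $t$, can one go below the coefficient $2t$ with a running time whose exponent does not depend on $t$?
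\end{problem}

Both answers are yes, and the running time can be almost linear. The main step lets the sender and the receiver cut their words into short blocks so that block number $i$ is the same for both, except next to an edit.

Section~\ref{sec:result} states the results and relates the method to earlier work. Section~\ref{sec:prelim} collects three preliminary tools. Section~\ref{sec:construction} contains the construction and its analysis. Section~\ref{sec:example} gives two small examples, and Section~\ref{sec:conclusion} describes what remains open.

\section{Our Result: From Edits to Errors That Preserve Positions}\label{sec:result}

\subsection{Error model and the sphere-packing bound}

An \textbf{\emph{edit}} inserts, deletes, or substitutes one bit. A code $\mathcal C\subseteq\{0,1\}^n$ has redundancy $n-\log|\mathcal C|$. It has \textbf{\emph{list size}} $\ell$ for $t$ edits if every word is within $t$ edits of at most $\ell$ codewords. It \textbf{\emph{corrects}} $t$ edits if $\ell=1$. For constant $\ell$, Levenshtein's packing argument forces redundancy at least $t\log n-O(1)$, even for deletions alone~\cite{Lev66}; see also~\cite{Lin26}. Throughout, $n$ is sufficiently large, and implicit constants may depend on $t$ and $\epsilon$.

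We reduce this model to a simpler one. Write $[q]=\{0,\dots,q-1\}$. A \textbf{\emph{burst}} is a pair of positions $\{i,i+1\}$. Two sequences in $[q]^N$ are \textbf{\emph{$s$-close}} if $s$ bursts cover all the positions where they differ. A map $H$ on $[q]^N$ has \emph{list size $\ell$ for $t$ bursts} if, for every $v'$, it takes each value at most $\ell$ times on the sequences that are $t$-close to $v'$. A \emph{decoder} for $H$ lists these sequences, given $v'$ and the value. A map that separates all distinct $2t$-close sequences has list size one.

\subsection{From stable cuts to an efficient construction}

The construction has four parts.
\begin{enumerate}
\item \textbf{Part 1: Make one cut (Section~\ref{sec:one}).} We give several options for ending the next block. At least one of them leads both parties to matching cuts.
\item \textbf{Part 2: Agree on all cuts (Section~\ref{sec:all}).} Naming an option for every block would be far too expensive. We arrange that one short option determines all the others, in a way that edits cannot disturb.
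\item \textbf{Part 3: Correct two bursts (Section~\ref{sec:two}).} We use two checksums of about $\log n$ bits each.
\item \textbf{Part 4: Correct $t$ bursts (Section~\ref{sec:many}).} We use a constant number of polynomial checksums.
\end{enumerate}

Parts 1 and 2 prove the following reduction.

\begin{theorem}[Reduction]\label{thm:reduction}
Fix $t\ge1$. There are integers $N$ and $q$, computable from $n$, with
\[
 n\le N\le n\log n,\qquad \log q=O\Bigl(\frac{\log n\,\log\log\log n}{\log\log n}\Bigr),
\]
for which the following holds. Let $H:[q]^N\to\{0,1\}^\rho$, where $\rho=O(\log n)$, have list size $\ell$ for $t$ bursts. Then there is a binary code of length $n$ and redundancy $\rho+O(\log n/\log\log n)$ with list size $(2t+1)\ell$ for $t$ edits. If $\ell=1$, the code corrects $t$ edits. Its encoder and decoder are deterministic and take time $n^{1+o(1)}$ when $\ell=O(1)$, apart from $O(1)$ calls to $H$ and its decoder.
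\end{theorem}

Adding Part 3 or Part 4 gives our codes.

\begin{theorem}[Main result]\label{thm:main}
There are binary codes of length $n$ that correct two edits and have redundancy
\[
 2\log n+O\Bigl(\frac{\log n}{\log\log\log n}\Bigr).
\]
Construction, encoding, and decoding, including recovery of the message, are deterministic and take time $n^{1+o(1)}$.
\end{theorem}

\begin{theorem}[Any fixed number of edits]\label{thm:general}
For every fixed $t\ge1$ and $\epsilon>0$, there are binary codes of length $n$ that
\begin{enumerate}
\item[(a)] correct $t$ edits with redundancy at most $(2t-1+\epsilon)\log n$;
\item[(b)] have list size $O(1)$ for $t$ edits with redundancy at most $(t+\epsilon)\log n$.
\end{enumerate}
In both cases, construction, encoding, and decoding are deterministic and take time $O(n^{1+\epsilon})$.
\end{theorem}

The coefficients $2$ in Theorem~\ref{thm:main} and $t$ in Theorem~\ref{thm:general}(b) cannot be lowered.

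\subsection{Comparison with prior constructions}

Many deletion codes cut a word at patterns found in its content~\cite{BGZ18,SB21,CJLW22}. An edit can create or destroy such a pattern, which renumbers all later blocks. En Gad~\cite{EG26} avoids numbering by hashing substring counts. Our blocks keep their numbers under every allowed error, so a checksum may use those numbers algebraically.

Part 2 is what makes this possible. We sample options with probabilities that change little under an edit, as in the exponential mechanism of differential privacy~\cite{MT07}. Correlated sampling~\cite{KT02,Hol09}, implemented by isolation~\cite{VV86}, then gives both parties the same sample. Related arguments yield low-diameter decompositions~\cite{LS93,MPX13} and noise-resistant rounding~\cite{KORW08}. Sampling all the options at once would take exponential time. We instead apply the method recursively to small groups. The recursion succeeds because an edit affects only a bounded number of members of each group.

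The random choices are replaced by message bits. This is the seed recycling of~\cite{BWHV26,XC26}, which we carry out with the additive signed bounds of~\cite{GSY26}.

Part 3 uses Behrend's sphere method~\cite{Beh46}. Ruzsa combined this method with a parabola to avoid four-term equations~\cite{Ruz93}. The closest coding result is Yekhanin's construction with coefficient $2$ for two substitutions over any fixed alphabet~\cite{Yek26}. We must also handle a growing alphabet and errors that touch two adjacent symbols, so we give a separate proof. Part 4 is a deterministic form of the random algebraic method~\cite{Bukh15}, followed by a coloring step of Linial~\cite{Lin92}, which Li, Gabrys, and Farnoud brought to edit correction~\cite{LGF25}.

\section{Preliminaries: Alignments, Sketches, and Seed Selection}\label{sec:prelim}

\subsection{Alignments}

We write $x(p,p']$ for the substring $x_{p+1}\cdots x_{p'}$. Suppose that $y$ is obtained from $x$ by at most $t$ edits, and fix an alignment of the two words. The \emph{location} of an edit is $i$ if it deletes $x_i$, substitutes $x_i$, or inserts a bit between $x_i$ and $x_{i+1}$. Let $\pi(p)$ be $p$ plus the number of insertions minus the number of deletions with location at most $p$. Thus $|\pi(p)-p|\le t$.

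An interval is \textbf{\emph{clean}} if it contains no location. On a clean interval $[p,p']$, the map $\pi$ is a translation and $x(p,p']=y(\pi(p),\pi(p')]$. For every interval, $x(p,p']$ is within $t$ edits of $y(\pi(p),\pi(p')]$, and hence within $3t$ edits of $y(p,p']$.

\subsection{Sketches of short blocks}

The next lemma is an instance of syndrome compression~\cite{SGBSC20}.

\begin{lemma}[Block sketches]\label{lem:sketch}
There is a map $\sk$ from words of length at most $2B$ to $[q]$, where $q=B^{O(1)}$, such that $\sk(X)$ determines $|X|$, and $X$ can be recovered from $\sk(X)$ and any word within $3t$ edits of $X$. Evaluation and recovery take time $B^{O(1)}$.
\end{lemma}
\begin{proof}
Read words as binary integers. Consider the product of $|X-X'|$ over all $X'\ne X$ of the same length within $6t$ edits of $X$. It has $B^{O(1)}$ bits, so its least non-divisor $\mu$ is $B^{O(1)}$. Put $\sk(X)=(|X|,\mu,X\bmod\mu)$. Recovery tests all words within $3t$ edits of the given word.
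\end{proof}

\subsection{Choosing seeds with message bits}

Set $L=\lceil2^{10}\log n\rceil$.

\begin{lemma}[Seed selection]\label{lem:seed}
Let $\mathcal S$ be a finite set with at least two elements. For $j\le J\le n^2$ and $i\le L$, let $S_{j,i}\subseteq\mathcal S$ have size at least $2^{-8}|\mathcal S|$. Say that $s\in\mathcal S^L$ \emph{covers} $j$ if $s_i\in S_{j,i}$ for some $i$. There is an injection from strings of $\lfloor L\log|\mathcal S|\rfloor-1$ bits to sequences that cover every $j$. Given the sets, it can be evaluated and inverted in time $J(L|\mathcal S|)^{O(1)}$.
\end{lemma}
\begin{proof}
We follow~\cite{GSY26}. For a prefix $s$ of length $i$, put
\[
 V(s)=|\mathcal S|^{L-i}-\sum_{j\text{ not covered by }s}\ \prod_{i'>i}\bigl(|\mathcal S|-|S_{j,i'}|\bigr).
\]
If $i<L$, then $V(s)$ is the sum of $V$ over the one-symbol extensions of $s$. At the empty prefix, $V\ge|\mathcal S|^L/2$, because $J(1-2^{-8})^L\le1/2$. At a full sequence, $V\le1$, with equality exactly when every $j$ is covered.

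Read the input as an index $m$ and maintain $0\le m<V(s)$. Assign consecutive intervals of lengths $\max\{0,V(s')\}$, starting at zero, to the extensions $s'$ of $s$. Their total length is at least $V(s)$. Move to the extension whose interval contains $m$, and subtract the left endpoint of that interval from $m$. At the end, $V=1$ and $m=0$. The input is therefore the sum of the subtracted endpoints, which the sequence determines.
\end{proof}

Transmitting the chosen sequence takes $\lceil L\log|\mathcal S|\rceil$ bits. Each use of the lemma thus adds at most two bits of redundancy.

\section{The construction}\label{sec:construction}

Parts 1 and 2 use the parameters
\[
 k=\lceil\sqrt{\log n}\,\rceil,\qquad h=\lceil\log n/\log k\rceil,\qquad N=k^h .
\]
Let $G$ be the least power of four exceeding $(\log\log n)^{6h}$, and put
\[
 W=4GL,\qquad B=4W,\qquad \lambda=32t\sqrt G+1 .
\]
Then $h=O(\log n/\log\log n)$ and $\log B=O(h\log\log\log n)$. In particular $B=n^{o(1)}$, and the alphabet size $q$ of Lemma~\ref{lem:sketch} satisfies the bound in Theorem~\ref{thm:reduction}.

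It is convenient to work with infinite words. Given an alignment of $x$ and $y$ with at most $t$ edits, a position $p'$ of $y$ \textbf{\emph{matches}} a position $p$ of $x$, written $p\sim p'$, if
\[
 |p'-p|\le\lambda,\qquad\text{and}\qquad p'=\pi(p)\ \text{ whenever }[p-4G,p+4G]\text{ is clean}.
\]
Note that $0\sim0$.

A \textbf{\emph{parser}} of size $m$ has a finite set $\mathcal O$ of options. To each infinite word $x$, start $p\ge0$, and option $o$, it assigns a weight $\omega_x(p,o)\in[0,1]$ and cuts $p=c_0<c_1<\dots<c_m$, with consecutive differences in $[B,2B]$. The weight and the numbers $c_i-p$ must depend only on $o$ and $x(p,p+2mB]$. We need two properties.
\begin{itemize}
\item The parser is \textbf{\emph{$\eta$-stable}} if the following holds for every aligned pair $x,y$, all $p\sim p'$, and every option $o$. First, $|\omega_x(p,o)-\omega_y(p',o)|\le\eta$. Second, if $\omega_x(p,o)>\eta$, then the two sequences of cuts satisfy $c_i\sim c'_i$ for all $i$.
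\item The parser is \textbf{\emph{complete for $x$}} if every start in $x$ has an option of weight one.
\end{itemize}

\subsection{Part 1: Making one cut}\label{sec:one}

Let $\clip_I(z)$ be the point of the interval $I$ nearest to $z$. With $r=2^{-15}G$, define
\[
 T_x(p)=\clip_{[-1,1]}\Bigl(G^{-1/2}\sum_{i=p+1}^{p+G}(-1)^{x_i}\Bigr),\qquad
 \varphi_x(p)=\frac1r\sum_{i=0}^{r-1}T_x(p+i).
\]
The value $\varphi_x(p)$ depends only on $x(p,p+2G]$. One edit changes each prefix sum of the signs $(-1)^{x_i}$ by at most two. Consequently, if $y$ is within $t$ edits of $x$, then for all $p$,
\begin{equation}\label{eq:smooth}
 |\varphi_x(p)-\varphi_y(p)|\le4t/\sqrt G,\qquad |\varphi_y(p+1)-\varphi_y(p)|\le2/r .
\end{equation}

Call $a$ a \textbf{\emph{site}} of $x$ if $\varphi_x(a)\ge1/4$ and $\varphi_x(a+2G)\le-1/4$. This is a property of $x(a,a+4G]$. Sites can be created by adding a mask modulo two.

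\begin{lemma}[Masks]\label{lem:mask}
There is an explicit family of $G^{O(1)}$ masks of length $4G$ such that, for every word of length $4G$, at least a $2^{-8}$ fraction of the masks make position $0$ a site.
\end{lemma}
\begin{proof}
Draw the two halves of the mask independently from a four-wise independent family of size $G^{O(1)}$ that is closed under complementation, such as the dual of an extended BCH code~\cite{AS16}. Let $Z$ be the normalized sum that defines $T(0)$ for the masked word. Then $\mathbb EZ^2=1$ and $\mathbb EZ^4\le3$. The Paley--Zygmund inequality gives $\Pr[Z^2\ge1/4]\ge3/16$, so by symmetry $\Pr[T(0)\ge1/2]\ge3/32$.

For $i<r$ we have $\mathbb E|T(i)-T(0)|\le\sqrt{2r/G}=2^{-7}$. Markov's inequality gives $\Pr[|\varphi(0)-T(0)|>1/4]\le1/32$. Hence $\varphi(0)\ge1/4$ with probability at least $1/16$. In the same way, and independently, $\varphi(2G)\le-1/4$ with probability at least $1/16$.
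\end{proof}

\begin{lemma}[One block]\label{lem:one}
There is an $O(G^{-1/2})$-stable parser of size one with $2W$ options. It is complete for every word that has a site in each interval $[jW,(j+1)W)$, $j\ge0$.
\end{lemma}
\begin{proof}
For a start $p$ and an option $0\le o<2W$, put $a=p+B+o$. The weight and the cut are
\begin{align*}
 \omega_x(a)&=\clip_{[0,1]}\bigl(8\min\{\varphi_x(a),-\varphi_x(a+2G)\}-1\bigr),\\
 c_x(a)&=a+\Bigl\lfloor\sum_{i=a}^{a+2G-1}\clip_{[0,1]}\bigl(\tfrac12+4\varphi_x(i)\bigr)\Bigr\rfloor .
\end{align*}
Both read only $x(a,a+4G]$, and $a\le c_x(a)\le a+2G$. This defines a parser. Sites have weight one, which proves completeness.

If $\omega_x(a)>0$, the summand equals one at $i=a$ and zero at $i=a+2G$. Therefore
\begin{equation}\label{eq:flat}
 \omega_x(a)>0\quad\Longrightarrow\quad c_x(a+1)=c_x(a).
\end{equation}

Now let $p\sim p'$ and $a'=p'+B+o$, so that $|a'-a|\le\lambda$. Put $\eta=8(4t/\sqrt G+2\lambda/r)=O(G^{-1/2})$. By~\eqref{eq:smooth}, $\omega_y$ is within $\eta$ of $\omega_x(a)$ throughout $[a-\lambda,a+\lambda]$. This proves the first stability condition.

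If $\omega_x(a)>\eta$, then $\omega_y$ is positive on that interval, and~\eqref{eq:flat} gives
\[
 c_y(a')=c_y(a)=c_y(\pi(a)).
\]
By~\eqref{eq:smooth}, $|c_y(a)-c_x(a)|\le1+2G\cdot16t/\sqrt G=\lambda$. If the interval of radius $4G$ around $c_x(a)$ is clean, then so is $[a,a+4G]$, and $c_y(\pi(a))=\pi(c_x(a))$. Thus $c_x(a)\sim c_y(a')$.
\end{proof}

\subsection{Part 2: Agreeing on all cuts}\label{sec:all}

Running a parser $\kappa$ times in succession gives $|\mathcal O|^\kappa$ combinations of options. The next lemma reduces these to $L$ options. Its cost in stability is only logarithmic in $\kappa$.

\begin{lemma}[Combining parsers]\label{lem:combine}
Consider an $\eta$-stable parser of size $m$ with $|\mathcal O|\ge2$ and $\eta\ge1/G$. Let $\kappa\ge1$ and $\beta=\lceil\log(2\kappa|\mathcal O|)\rceil$, and suppose that $\beta\eta$ is below a sufficiently small constant. There is an $O(\beta\eta)$-stable parser of size $\kappa m$ whose options form a set $\mathcal S$ of size $2^{O(\beta\kappa)}$. If the original parser is complete for $x$, then at every start in $x$, at least $|\mathcal S|/32$ of the new options have weight one.
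\end{lemma}
\begin{proof}
A \emph{candidate} is a tuple $\mathbf o=(o_1,\dots,o_\kappa)\in\mathcal O^\kappa$. Starting at $p_0=p$, run the original parser from $p_{j-1}$ with option $o_j$, and let $p_j$ be its last cut. Put
\[
 \omega_j=\omega_x(p_{j-1},o_j),\qquad
 Z_j=\max\Bigl\{1,\Bigl(\sum_{o\in\mathcal O}\omega_x(p_{j-1},o)^\beta\Bigr)^{1/\beta}\Bigr\},\qquad
 \Pi(\mathbf o)=\prod_{j=1}^\kappa(\omega_j/Z_j)^\beta .
\]
Let $Q$ be the least prime above $4^{\beta\kappa+1}$, and identify the candidates with distinct elements of $\F_Q$. The new options, called \emph{seeds}, are the $Q^2$ affine maps of $\F_Q$. Representing field elements by $1,\dots,Q$ and dividing by $Q$, a seed assigns a number $U(\mathbf o)\in\{1/Q,\dots,1\}$ to each candidate. For a random seed these numbers are uniform and pairwise independent.

Define the \emph{strength} of a candidate by
\[
 \sigma(\mathbf o)=\max\Bigl\{\frac14,\ \min\Bigl\{\omega_1,\dots,\omega_\kappa,\frac{\Pi(\mathbf o)}{8U(\mathbf o)}\Bigr\}\Bigr\}.
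\]
Let $\sigma_1\ge\sigma_2$ be the two largest strengths. The new parser outputs the cuts of the strongest candidate, breaking ties lexicographically. Its weight is $\min\{1,4(\sigma_1-\sigma_2)\}$, rounded down to a multiple of $1/G$. It reads only $x(p,p+2\kappa mB]$.

\emph{Many seeds have weight one.} If the original parser is complete for $x$, then $\Pi$ is the probability distribution obtained by drawing each $o_j$ in turn with probability $(\omega_j/Z_j)^\beta$. Call a candidate \emph{safe} if all its weights $\omega_j$ are at least $1/2$. The unsafe candidates have total probability at most $\kappa|\mathcal O|2^{-\beta}\le1/2$. A safe candidate has
$\Pi(\mathbf o)\ge(2^{-\beta}/|\mathcal O|)^\kappa\ge4/Q$.

For a safe $\mathbf o$, consider the event
\[
 U(\mathbf o)\le\Pi(\mathbf o)/4,\qquad U(\mathbf o')\ge\Pi(\mathbf o')/2\quad\text{for all }\mathbf o'\ne\mathbf o .
\]
The first condition has probability $\lfloor Q\Pi(\mathbf o)/4\rfloor/Q\ge\Pi(\mathbf o)/8$. Given the first, pairwise independence and a union bound show that the second fails with probability at most $1/2$. These events are disjoint for different $\mathbf o$, so one of them occurs with probability at least $1/32$. When it does, $\sigma_1\ge1/2$ and $\sigma_2=1/4$, and the weight is one.

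\emph{Stability.} Fix a seed, starts $p\sim p'$, and a candidate. Primes will denote quantities computed on $y$. Suppose first that $\omega_j\le1/8$ for some $j$, and take the first such $j$. The earlier weights exceed $\eta$, so $p_{j-1}\sim p'_{j-1}$. Hence $\omega'_j\le1/8+\eta\le1/4$, and both strengths equal $1/4$.

Otherwise every $\omega_j$ exceeds $1/8$, and all the cuts of this candidate match. We have $|\omega_j-\omega'_j|\le\eta$. The triangle inequality for the $\ell_\beta$ norm gives $|Z_j-Z'_j|\le|\mathcal O|^{1/\beta}\eta\le2\eta$. Each ratio $\omega_j/Z_j$ therefore changes by a factor $1+O(\eta)$.

Most of these ratios do not change at all. If $[p_{j-1}-4G,p_{j-1}+2mB]$ is clean, then $p'_{j-1}=\pi(p_{j-1})$, and the two runs read identical substrings at step $j$. This interval has length at most $3mB$, and successive starts are at least $mB$ apart. Each edit thus lies in at most four of these intervals, so at most $4t$ ratios change. It follows that $\Pi'/\Pi=1+O(\beta\eta)$.

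In both cases the strength changes by at most some $\delta=O(\beta\eta)$. The new weight therefore changes by at most $8\delta+1/G$. If its value on $x$ exceeds this amount, then $\sigma_1-\sigma_2>2\delta$, so the same candidate is strongest on $y$. That candidate has strength above $1/4$ on $x$. It falls under the second case, and its cuts match.
\end{proof}

\paragraph*{Proof of Theorem~\ref{thm:reduction}.}
A codeword consists of $n_0$ payload bits followed by a protected tag. The length of the tag depends only on $n$, $t$, and $\rho$, and this determines $n_0$. The message consists of a word $u\in\{0,1\}^{n_0}$ and the inputs to $h+2$ applications of Lemma~\ref{lem:seed}.

\emph{Encoding.} Extend $u$ by infinitely many zeros. Divide it into chunks of length $W$, and each chunk into $L$ windows of length $4G$. There are at most $n$ different chunks. By Lemmas~\ref{lem:mask} and~\ref{lem:seed}, message bits select $L$ masks whose concatenation creates a site in every chunk. Add this concatenation to every chunk, and call the resulting infinite word $x$. Beyond position $n_0$, it has period $W$ and is determined by the masks.

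The parser of Lemma~\ref{lem:one} is complete for $x$. Apply Lemma~\ref{lem:combine} once with $\kappa=1$, and then $h$ times with $\kappa=k$. After each application, use Lemma~\ref{lem:seed} to retain a list of $L$ seeds such that every start has a retained seed of weight one. By periodicity, only the starts below $n_0+W$ need to be covered. The retained seeds are the options for the next application, so every parser in the sequence is complete for $x$.

The first application has $\beta=O(\log n)$, and the others have $\beta=O(\log\log n)$. For some constant $C$, every stability parameter and every product $\beta\eta$ is therefore at most
\[
 C\log n\,(C\log\log n)^hG^{-1/2}=o(1).
\]
This justifies all the applications. The last parser has size $N$. Choose one of its $L$ options that has weight one at start $0$. Let $c_0,\dots,c_N$ be the resulting cuts, and note that $c_N\ge n_0$. Define
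\[
 v_i=\sk\bigl(x(c_{i-1},c_i]\bigr),\qquad 1\le i\le N .
\]
The payload is $x(0,n_0]$. The tag lists the masks, the retained seeds, the chosen option, and $H(v)$. It has $(\log n)^{O(1)}$ bits. We protect it against $2t$ edits with the code of~\cite{GSY26}, which has logarithmic redundancy and deterministic polynomial-time algorithms for any fixed number of edits. The total redundancy is at most
\[
 \rho+2(h+2)+O(\log\log n).
\]

\emph{Decoding.} The suffix of the received word that has the length of the protected tag is within $2t$ edits of it. We can therefore recover the tag, and all codewords within $t$ edits of the received word share this tag. One of the $2t+1$ prefixes with length between $n_0-t$ and $n_0+t$ is within $t$ edits of the payload. We process each prefix as follows.

Append the known tail of $x$ to the prefix, obtaining an infinite word $y$. Run the parser described by the tag on $y$, from start $0$ and with the chosen option. Let $v'$ be the sequence of sketches of the resulting blocks. For a prefix within $t$ edits of the payload, stability gives $c_i\sim c'_i$ for all $i$. The $i$th blocks then agree whenever $[c_{i-1}-4G,c_i+4G]$ is clean. Since $B>8G$, each edit lies in at most two of these intervals, and they are consecutive. Thus $v$ and $v'$ are $t$-close.

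The decoder for $H$ now lists at most $\ell$ possibilities for $v$. The correct one gives all block lengths, and hence all the cuts $c_i$. Lemma~\ref{lem:sketch} recovers block $i$ from $v_i$ and $y(c_{i-1},c_i]$. Knowing $x$, we remove the masks, recompute the sets used in Lemma~\ref{lem:seed}, and invert the seed selections. Finally, we re-encode each resulting message and keep it if its codeword is within $t$ edits of the received word. This finds all such codewords, and there are at most $(2t+1)\ell$ of them.

Suppose that $\ell=1$ and that two codewords are within $t$ edits of one word. They have the same tag. Removing a common suffix preserves edit distance, so their payloads are within $2t$ edits of each other. Some word is then within $t$ edits of both payloads. Given that word and the tag, the procedure above produces just one payload, so the codewords coincide.

\emph{Running time.} For each parser, we tabulate the weight, the last cut, and the winning candidate at every start and for every seed. Both $x$ and $y$ are eventually periodic, so $O(n)$ starts suffice. The number of candidates and seeds is $W^{O(1)}$ in the first application and $2^{O(k\log\log n)}$ in the others. Rounding keeps all numbers to $n^{o(1)}$ bits. The tables, the seed selections, and the $N$ sketches therefore take time $n^{1+o(1)}$. Testing whether two words are within $t$ edits takes $O(n)$ steps.\qed

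\subsection{Part 3: Correcting two bursts}\label{sec:two}

We give each position $i$ an integer label $\alpha(i)$, and each symbol at that position an integer weight $w_i$. The main checksums will be $\sum w_i\alpha(i)$ and $\sum w_i\alpha(i)^2$. Two kinds of error could escape them. The choice of labels excludes errors made of two opposite pairs, and the choice of weights excludes the others.

Set
\[
 d=\lceil\log\log\log n\rceil,\qquad K=\lceil(2N)^{1/d^3}\rceil,\qquad b=K^d,\qquad M=K^{C_0},
\]
where $C_0$ is a sufficiently large absolute constant. Exponents in bounds of the form $K^{O(1)}$ will not depend on $C_0$. Call a quantity \textbf{\emph{small}} if it is at most $N^{O(1/d)}$. By Theorem~\ref{thm:reduction},
\begin{equation}\label{eq:room}
 d^{\,c}\log(qd)=o(\log N)\qquad\text{for every constant }c .
\end{equation}

\paragraph*{The labels.}
Let $g(i)$, for $-8\le i\le N+8$, be consecutive vectors of the reflected Gray code on $[b]^{d^2}$. They are distinct, and successive vectors differ by $\pm1$ in one coordinate. We extend them to a path that stays near a sphere. Below, $|\cdot|$ is the Euclidean norm.

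\begin{lemma}[A path near a sphere]\label{lem:sphere}
There are a number $R$ and explicit vectors $z(i)\in\{0,\dots,2db\}^{d^2+d}$, beginning with $g(i)$, such that
\[
 R-4dK\le|z(i)|^2\le R,\qquad \|z(i+1)-z(i)\|_\infty\le2dK .
\]
\end{lemma}
\begin{proof}
Put $Y_j=K^{d-j}$ and $\Theta=2d^2b^2-|g(i)|^2\in[d^2b^2,2d^2b^2]$. Append $\theta_0,\dots,\theta_{d-1}$ to $g(i)$, where
\[
 \theta_0=\lfloor\sqrt\Theta\rfloor,\quad r_0=\Theta-\theta_0^2,\qquad
 \theta_j=\Bigl\lfloor\sqrt{Y_j^2+r_{j-1}}\Bigr\rfloor,\quad r_j=Y_j^2+r_{j-1}-\theta_j^2 .
\]
Always $0\le r_j\le2\theta_j$, and $\theta_0\le2dY_0$. Suppose that $1\le j<d$ and $\theta_{j-1}\le2dY_{j-1}$. Then $\theta_j^2\le Y_j^2+4dKY_j$. This gives $Y_j\le\theta_j\le Y_j+2dK$ and, since $K\le Y_j$, also $\theta_j\le2dY_j$. The squares telescope:
\[
 |z(i)|^2=2d^2b^2+\sum_{j=1}^{d-1}Y_j^2-r_{d-1},\qquad 0\le r_{d-1}\le4dK .
\]
For $j\ge1$, the coordinate $\theta_j$ stays in a fixed interval of length $2dK$. When $i$ increases by one, $\Theta$ changes by at most $2b$, so $\theta_0$ changes by at most two.
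\end{proof}

Let $\alpha(i)$ be the integer whose digits in base $bM$ are the coordinates of $z(i)$. The labels are distinct and lie below $A=(bM)^{d^2+d}=N^{1+O(1/d)}$. Let $P$ be the least prime above $MA$. For integers $\gamma_i$ with $\sum|\gamma_i|\le K^{O(1)}$, we have
\begin{equation}\label{eq:lift}
 \sum_i\gamma_i\alpha(i)\equiv0\pmod P\quad\Longrightarrow\quad
 \sum_i\gamma_i\alpha(i)=0\quad\Longrightarrow\quad\sum_i\gamma_iz(i)=0 .
\end{equation}
Indeed, the integer sum has absolute value below $P$, and each coordinate of the vector sum has absolute value below the base $bM$.

\paragraph*{The weights.}
The \textbf{\emph{type}} of position $i$ in $v\in[q]^N$ consists of $v_i$, the residue $i\bmod9$, and the differences $g(i')-g(i)$ for $|i'-i|\le8$. Number the types by integers below $q_1=qd^{O(1)}$. Associate with type $\tau$ the linear form
\[
 w_\tau(X)=X_0+\tau X_1+\dots+\tau^{15}X_{15}.
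\]
By the Vandermonde determinant, any sixteen distinct types have linearly independent forms. Call an integer linear form \emph{bounded} if its coefficients have absolute value at most $\Lambda=16q_1^{15}$.

Behrend's argument applies to an equation in which all coefficients but one are positive. By keeping the coefficients as forms, we can choose their signs after seeing the equation.

\begin{lemma}[A coloring for many equations]\label{lem:color}
There are a point $\xi\in\Z^{16}$ and a coloring $\chi$ of $[A]$ with a small number of colors, computable in time $(\log n)^{O(1)}$, with the following properties.
\begin{enumerate}
\item[(a)] Every nonzero bounded form $e$ satisfies $0<|e(\xi)|\le K$.
\item[(b)] Let $e_1,\dots,e_m$, where $2\le m\le4$, be bounded forms with sum zero. Suppose that $e_1,\dots,e_{m-1}$ are all positive at some real point. If $a_1,\dots,a_m$ have the same color and $\sum_je_j(\xi)a_j=0$, then $a_1=\dots=a_m$.
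\end{enumerate}
\end{lemma}
\begin{proof}
Put $u=\lceil A^{1/d^{19}}\rceil$ and $\xi_s=u^{d^s}$ for $0\le s\le15$. By~\eqref{eq:room}, $u\ge200\Lambda$ and $16\Lambda u^{d^{15}}=N^{O(1/d^4)}\le K$. The $\xi_s$ are distinct powers of $u$, so (a) follows.

Write $a\in[A]$ with $d^{19}$ digits in base $u$, and divide the digits into $d^3$ groups of $d^{16}$. This gives
\[
 a=\sum_{l<d^3}a^{(l)}(\xi)\,u^{ld^{16}},
\]
where each polynomial $a^{(l)}(X)$ has coefficients in $[u]$ and degree at most $d-1$ in each variable. Let $\mathbf a(X)$ be the vector of these polynomials. The color of $a$ records
\begin{enumerate}
\item[(i)] the quotient of every digit on division by $\lfloor u/(100\Lambda)\rfloor$;
\item[(ii)] every digit whose monomial has degree $d-1$ in some variable;
\item[(iii)] the polynomial $|\mathbf a(X)|^2=\sum_la^{(l)}(X)^2$.
\end{enumerate}
These records have at most $O(\Lambda)^{d^{19}}$, $u^{16d^{18}}$, and $(d^{19}u^2)^{(2d)^{16}}$ values, respectively. All three numbers are small by~\eqref{eq:room}.

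For (b), put $\delta_j=\mathbf a_j-\mathbf a_m$. By (ii), its entries have degree at most $d-2$ in each variable. By (i), their coefficients have absolute value below $u/(100\Lambda)$. The entries of $\sum_{j<m}e_j\delta_j$ therefore have degree at most $d-1$ in each variable, and their coefficients have absolute value below $u$. These coefficients form a signed base-$u$ expansion of
\[
 \sum_{j<m}e_j(\xi)(a_j-a_m)=0,
\]
so they all vanish. Using (iii), we obtain the polynomial identity
\[
 \sum_{j<m}e_j|\delta_j|^2=\sum_{j<m}e_j\bigl(|\mathbf a_j|^2-|\mathbf a_m|^2\bigr)-2\Bigl\langle\sum_{j<m}e_j\delta_j,\ \mathbf a_m\Bigr\rangle=0 .
\]
The forms $e_1,\dots,e_{m-1}$ are positive on a nonempty open set. Every $\delta_j$ vanishes on this set, and hence vanishes identically.
\end{proof}

\paragraph*{The checksums.}
If position $i$ has type $\tau$ in $v$, put $w_i(v)=w_\tau(\xi)$. The \textbf{\emph{feature}} $\psi_i(v)$ consists of this type together with
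\[
 \bigl(\chi(\alpha(i')),\ z(i')\bmod M\bigr)\qquad\text{for }|i'-i|\le8 .
\]
The number of possible features is small, since $M^{d^2+d}$ is small. Number them by distinct residues modulo a small prime $P_0>16$. Define
\[
 H(v)=\Bigl(\sum_iw_i(v)\alpha(i)\bmod P,\ \ \sum_iw_i(v)\alpha(i)^2\bmod P,\ \ \Bigl(\sum_i\psi_i(v)^j\bmod P_0\Bigr)_{j=0}^{15}\Bigr).
\]
This takes $(2+O(1/d))\log N$ bits.

\begin{lemma}[Two bursts]\label{lem:two}
Distinct $4$-close sequences have different values of $H$.
\end{lemma}
\begin{proof}
Suppose that $v\ne v'$ are $4$-close and $H(v)=H(v')$. Let $S$ be the set of at most eight positions where they differ. At most sixteen features of $v$ and $v'$ occur on $S$. The last sixteen checksums and the Vandermonde determinant show that $v$ and $v'$ have the same multiset of features on $S$.

\emph{Grouping the errors.} Some residue class modulo nine misses $S$. Its members divide $S$ into nonempty groups $S_1,\dots,S_m$, with $S_j\subseteq(p_j,p_j+9)$ for distinct members $p_j$ of that class. The part of a burst that lies in $S$ belongs to a single group, so $m\le4$. Put $\Delta_i=w_i(v)-w_i(v')$ and $a_j=\alpha(p_j)$, and define
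\[
 E_j=\sum_{i\in S_j}\Delta_i,\qquad
 F_j=\sum_{i\in S_j}\Delta_i(\alpha(i)-a_j),\qquad
 I_j=\sum_{i\in S_j}\Delta_i(\alpha(i)-a_j)^2 .
\]
Let $e_j$ be the sum of the forms of the types of $v$ on $S_j$, minus the corresponding sum for $v'$. It is bounded, and $E_j=e_j(\xi)$. The types in this expression are distinct, and all the types occurring on $S$ have independent forms. Hence $e_j\ne0$, the form $e_j$ determines its signed set of types, and two proportional forms $e_j,e_{j'}$ are equal up to sign.

The \emph{profile} of group $j$ is the list of pairs $(\chi(\alpha(i)),z(i)\bmod M)$ for $p_j\le i\le p_j+8$. Any feature in the group determines its profile. The features therefore cancel among the groups having any given profile. A profile also determines the differences $z(i)-z(p_j)$, whose entries are below $M/2$ in absolute value, and hence the differences $\alpha(i)-a_j$. It follows that
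\begin{equation}\label{eq:profile}
 \sum e_j=0\quad\text{and}\quad\sum F_j=0\qquad\text{over the groups with any given profile.}
\end{equation}
In particular, each profile that occurs does so at least twice.

\emph{Case 1: all the forms but one are positive at some real point.} By~\eqref{eq:profile}, there is only one profile, so the $a_j$ have the same color. The first checksum,~\eqref{eq:profile}, and~\eqref{eq:lift} give $\sum_jE_ja_j=0$. Lemma~\ref{lem:color}(b) makes the $a_j$ equal, a contradiction.

\emph{Case 2: otherwise.} We first show that the groups form two opposite pairs. By Gordan's theorem, every $m-1$ of the forms satisfy a nontrivial linear relation with nonnegative coefficients. This is impossible for $m=2$. For $m=3$ it would give $e_1=-e_2$ and then $e_3=0$. Thus $m=4$.

If the four forms are proportional, they are $e,-e,e,-e$ in some order. Otherwise their space of relations has dimension exactly two, because it contains both $(1,1,1,1)$ and a nonzero vector with a zero coordinate. The nonnegative relations form a cone with two extreme rays. Each coordinate vanishes on one of these rays, so the rays have disjoint supports. They span $(1,1,1,1)$, and neither support is a single index, since $e_j\ne0$. In either situation we may number the groups so that
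\[
 e_2=-e_1,\qquad e_4=-e_3 .
\]
We may also assume that each pair shares a profile. This is automatic if there is one profile, and if there are two we pair by profile using~\eqref{eq:profile}. Then $(E_2,F_2,I_2)=-(E_1,F_1,I_1)$, and likewise for groups $3$ and $4$.

Define the centers of mass
\[
 \mu_j=\frac1{E_j}\sum_{i\in S_j}\Delta_i\alpha(i),\qquad \mathbf m_j=\frac1{E_j}\sum_{i\in S_j}\Delta_iz(i).
\]
Group $j$ contributes $E_j\mu_j$ to the difference of the first checksums, and $E_j\mu_j^2+I_j-F_j^2/E_j$ to that of the second. The terms $I_j-F_j^2/E_j$ cancel in pairs. Modulo $P$, we obtain
\[
 E_1(\mu_1-\mu_2)\equiv-E_3(\mu_3-\mu_4),\qquad E_1(\mu_1^2-\mu_2^2)\equiv-E_3(\mu_3^2-\mu_4^2).
\]
Since $\mu_1-\mu_2=a_1-a_2\not\equiv0$, division gives $\mu_1+\mu_2\equiv\mu_3+\mu_4$. Clearing denominators and applying~\eqref{eq:lift} yields the equalities of rational vectors
\begin{equation}\label{eq:line}
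 E_1(\mathbf m_1-\mathbf m_2)=-E_3(\mathbf m_3-\mathbf m_4),\qquad \mathbf m_1+\mathbf m_2=\mathbf m_3+\mathbf m_4 .
\end{equation}

Each center is close to the sphere. Indeed, the coefficients $\nu_i=\Delta_i/E_j$, for $i\in S_j$, have sum one and absolute value at most $K$. By Lemma~\ref{lem:sphere},
\[
 |\mathbf m_j|^2=\sum_i\nu_i|z(i)|^2-\sum_{i<i'}\nu_i\nu_{i'}|z(i)-z(i')|^2
\]
is within $K^{O(1)}$ of $R$. The parallelogram law and~\eqref{eq:line} now give
\[
 \bigl|1-E_1^2/E_3^2\bigr|\cdot|\mathbf m_1-\mathbf m_2|^2
 =2\bigl||\mathbf m_1|^2+|\mathbf m_2|^2-|\mathbf m_3|^2-|\mathbf m_4|^2\bigr|\le K^{O(1)}.
\]
Because groups $1$ and $2$ share a profile, $\mathbf m_1-\mathbf m_2=z(p_1)-z(p_2)$ is a nonzero vector divisible by $M$. If $E_1^2\ne E_3^2$, the left side is at least $M^2/K^2$, which is impossible for large $C_0$. Hence $E_1=\pm E_3$.

After exchanging groups $3$ and $4$ if necessary, $E_3=-E_1$, and~\eqref{eq:line} gives $\mathbf m_1=\mathbf m_3$. The bounded form $e_1+e_3$ vanishes at $\xi$, so it is zero. Groups $1$ and $3$ therefore have the same types with opposite signs. Types record the local steps of the Gray code, so $\mathbf m_1-z(p_1)$ and $\mathbf m_3-z(p_3)$ agree in their first $d^2$ coordinates. Thus $g(p_1)=g(p_3)$, contradicting $p_1\ne p_3$.
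\end{proof}

\paragraph*{Proof of Theorem~\ref{thm:main}.}
By Lemma~\ref{lem:two}, $H$ has list size one for two bursts. The primes can be found by a sieve in time $n^{1+o(1)}$, and $H$ is a sum of $N$ terms, each computable in time $(\log n)^{O(1)}$.

To decode from $v'$, list the $O(Nq^2)$ distinct modifications of $v'$ within one burst, including the empty modification. Sort them by the changes they cause in $H$. These changes are distinct by Lemma~\ref{lem:two}. For each modification, look up the one that completes the required change $H(v)-H(v')$, and test whether the two affect disjoint positions. Such a pair exists, and every such pair produces $v$. This takes time $n^{1+o(1)}$. Theorem~\ref{thm:reduction} completes the proof.\qed

\subsection{Part 4: Correcting \texorpdfstring{$t$}{t} bursts}\label{sec:many}

This part is independent of Part 3. Fix a large constant $D$. Let $P$ now be the least prime with $P^D>N+1$, so that $q<P$ for large $n$. Let $\alpha(i)\in\F_P^D$ list the base-$P$ digits of $i$, least significant first. Then $\alpha(i+1)-\alpha(i)$ belongs to the set $\mathcal U$ of the $D$ nonzero vectors $(1,\dots,1,0,\dots,0)$.

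Over any field $F$, a \emph{$\kappa$-pattern} is a function $e:F^D\to F$ supported on $\kappa$ pairs $\{a,a+u\}$ with $u\in\mathcal U$. A \emph{$\kappa$-pattern at $a_0$} may also use one further pair $\{a_0,a_0+u\}$. For a polynomial map $f:F^D\to F^m$, write $f[e]=\sum_ae(a)f(a)$. Let $\Gamma(a_0,s)$ be the union of the supports of all $\kappa$-patterns $e$ at $a_0$ with $f[e]=s$.

We use three standard facts about algebraically closed fields~\cite{Mar02}. Their first-order theory has quantifier elimination. It is decidable in characteristic zero. A sentence true over $\mathbb C$ is true over $\overline{\F}_P$ for all sufficiently large primes $P$.

\begin{lemma}[Polynomial checksums]\label{lem:generic}
Let $m=\kappa(D+2)+3$. There are a constant $C$ and a polynomial map $f$ with integer coefficients, computable from $\kappa$ and $D$, such that over $\overline{\F}_P$, for all large $P$:
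\begin{enumerate}
\item[(a)] $f[e]\ne0$ for every nonzero $\kappa$-pattern $e$;
\item[(b)] $|\Gamma(a_0,s)|\le C$ for all $a_0$ and $s$.
\end{enumerate}
For $a_0$ and $s$ over $\F_P$, the set $\Gamma(a_0,s)\cap\F_P^D$ can be computed in $O(P)$ field operations.
\end{lemma}
\begin{proof}
Put $J=m+D+1$ and $C=J(2\kappa+2)$. Work first over $\mathbb C$, in the space of polynomial maps of degree at most $C$. Such maps take arbitrary values on any $C$ points.

A nonzero $\kappa$-pattern is described by $\kappa(D+2)<m$ parameters and finitely many discrete choices. It imposes $m$ independent linear conditions $f[e]=0$. The maps violating (a) therefore lie in a proper subvariety.

If (b) fails, we can successively choose $J$ patterns at $a_0$ with value $s$, each having a support point outside the earlier supports. They are linearly independent and involve at most $C$ points. They therefore impose $Jm$ independent linear conditions on $f$. The patterns, $a_0$, and $s$ are described by $J(m-1)+D+m<Jm$ parameters and finitely many discrete choices. The maps violating (b) thus also lie in a proper subvariety.

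Some integer map avoids both subvarieties. Properties (a) and (b) are first-order, so we can find one by enumeration, and it has these properties over $\overline{\F}_P$ for all large $P$.

Finally, the statement that some point of $\Gamma(a_0,s)$ begins with given coordinates is equivalent to a fixed quantifier-free formula. It can be tested in $O(1)$ field operations. We extend prefixes one coordinate at a time, trying all $P$ values. By (b), at most $C$ prefixes survive at each length.
\end{proof}

\paragraph*{Proof of Theorem~\ref{thm:general}.}
For $\kappa\ge t$, define $H_\kappa(v)=\sum_iv_if(\alpha(i))\in\F_P^m$. This takes $(\kappa+O(\kappa/D))\log N+O(1)$ bits. If $v$ and $v'$ are $t$-close, then $v-v'$ is a $\kappa$-pattern, and its support lies in $\Gamma(0,H_\kappa(v)-H_\kappa(v'))$. Compute this set, and try all symbol values on every choice of at most $t$ bursts that meet it. There are $O(1)$ choices of bursts. By Lemma~\ref{lem:generic}(a), each admits at most one solution. Thus $H_\kappa$ has constant list size and a decoder running in time $n^{1+o(1)}$. Theorem~\ref{thm:reduction} with $\kappa=t$ and large $D$ proves (b).

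For (a), take $\kappa=2t-1$. Join distinct positions $i,i'$ if their labels both lie in the support of some $2t$-pattern $e$ over $\overline{\F}_P$ with $f[e]=0$. Such a pattern is a $\kappa$-pattern at $\alpha(i)$ or at $\alpha(i)-u$ for some $u\in\mathcal U$. By Lemma~\ref{lem:generic}, the resulting graph has degree at most $(D+1)C$, and the neighbors of a position can be found in $O(P)$ field operations.

View each label as a polynomial of degree less than $D$. Let $\gamma$ be the least element of $\F_P$ at which the polynomial of $i$ differs from the polynomials of all its neighbors. It exists once $P>D(D+1)C$. Color $i$ by $\gamma$ together with the value of its polynomial at $\gamma$. This is a proper coloring by integers $c(i)<P^2$. With $P_1$ the least prime above $P^2$, append to $H_\kappa(v)$ the checksums
\[
 \sum_iv_i\,c(i)^j\bmod P_1,\qquad 0\le j<4t .
\]
If two distinct $2t$-close sequences agree under $H_\kappa$, then the at most $4t$ positions where they differ form a clique. These positions have distinct colors, so the new checksums separate the sequences by the Vandermonde determinant.

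The combined map has list size one and takes $(2t-1+O(t/D))\log N+O(1)$ bits. Computing all colors takes time $n^{1+1/D+o(1)}$. To decode, we test the list produced by $H_\kappa$ against the new checksums. Theorem~\ref{thm:reduction} with large $D$ proves (a).\qed

\section{Example}\label{sec:example}

We first illustrate Lemma~\ref{lem:combine} with $\kappa=2$ and two options, so that $\beta=3$. Suppose that the options have weights $1$ and $1/2$ at each relevant start. They are drawn with probabilities $8/9$ and $1/9$. Ignoring the denominator $Q$, take a seed with the values $U$ below.
\begin{center}
\begin{tabular}{cccc}
\hline
Candidate & $\Pi$ & $U$ & Strength\\
\hline
$(1,1)$ & $64/81$ & $1/8$ & $64/81$\\
$(1,2)$ & $8/81$ & $1/2$ & $1/4$\\
$(2,1)$ & $8/81$ & $1/2$ & $1/4$\\
$(2,2)$ & $1/81$ & $1/2$ & $1/4$\\
\hline
\end{tabular}
\end{center}
This seed has weight one. Suppose that edits lower the weight of the first option at the first start to $0.9$. The receiver then computes strength $0.9^3\cdot8/9=0.648$ for candidate $(1,1)$, and still $1/4$ for the others. It recovers both choices from the seed alone.

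To see why the labels in Part 3 matter, suppose that the labels were consecutive integers. Change the weights at labels $0,1,3,4$ by $-1,2,-2,1$, respectively. The changes form two opposite pairs, and both checksums miss them:
\[
 2\cdot1-2\cdot3+4=0,\qquad 2\cdot1^2-2\cdot3^2+4^2=0 .
\]
This is the configuration~\eqref{eq:line}, with four collinear points placed symmetrically about one midpoint. A sphere contains no four distinct collinear points. Lemma~\ref{lem:sphere} preserves enough of this property when each point is the center of mass of a burst.

\section{Conclusion}\label{sec:conclusion}

The optimal redundancy of binary codes for two deletions, and for two arbitrary edits, is $(2+o(1))\log n$, and deterministic almost-linear algorithms attain it. For every fixed $t$, the same reduction gives fast codes that approach En Gad's coefficient $2t-1$, and fast list-decodable codes that approach the optimal coefficient $t$.

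We have not determined the optimal coefficient for unique decoding when $t\ge3$. By Theorem~\ref{thm:reduction}, any better checksum for $t$ bursts of length two over the alphabet $[q]$ transfers to edits. Our results are also purely asymptotic. The error term in Theorem~\ref{thm:main} decays very slowly, and the constants in Theorem~\ref{thm:general} are large. It remains open whether two edits can be corrected with redundancy $2\log n+O(\log\log n)$, and whether the coefficient $2$ can be attained by a systematic encoder.

\end{document}
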